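\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Res}{Res}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\p}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title{Spectral Curves and the Classification of Scalar Integrable Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study scalar evolution equations of arbitrary order whose symmetries and canonical conservation laws have unbounded order. No polynomiality, homogeneity, dispersionless limit or Hamiltonian structure is assumed. To each such equation we attach a Coxeter number $h\in\{2,6\}$ and a pointed algebraic curve, both invariant under B\"acklund transformations. We prove that a curve occurs if and only if its genus is at most two for $h=2$, and at most one for $h=6$. The class with $h=6$ and genus one is represented by an explicit fifth order equation built from an arbitrary smooth plane cubic. This equation cannot be transformed into the Sawada--Kotera or the Kaup--Kupershmidt equation.
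\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classification of integrable hierarchies of evolutionary PDEs has been approached from two sides. In the project of Dubrovin and Zhang \cite{DZ} a hierarchy is regarded as a deformation of its dispersionless limit, and the deformations are controlled by cohomology. For a semisimple bihamiltonian limit they are classified by the central invariants \cite{CPS,DLZ}. Liu, Wang and Zhang \cite{LWZ1} enlarged the underlying complex to all derivations that commute with the total derivative, or equivalently to variational 1-forms. This allowed them to deform non-Hamiltonian symmetries, notably the Virasoro symmetries \cite{LWZ2}. For one dependent variable, the tau-symmetric deformations with nonzero dispersion have recently been classified \cite{BR,HI}.

This theory needs a dispersionless limit to start from, and even the Krichever--Novikov equation \cite{KN} is not presented as such a deformation. The symmetry approach \cite{MSS} assumes only the existence of higher symmetries, but it proceeds one order at a time. It has produced lists of equations $u_t=u_n+F$ for $n=2,3,5$, see \cite{MS}. When the coefficient of the highest derivative is not constant, the classification is unfinished already for $n=3$ \cite{HS}. Partial results in orders up to 15 are due to Bilge and Mizrahi \cite{BM}. Sanders and Wang \cite{SW} treated all orders for homogeneous polynomial equations and showed that every hierarchy contains an equation of order 2, 3 or 5. The same is conjectured without these restrictions \cite{MS}. The known nonlinearizable hierarchies are related to the KdV, Krichever--Novikov, Sawada--Kotera or Kaup--Kupershmidt equations, and the basic question is whether there are others.

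We answer this question in all orders, by constructing the spectral curve of an arbitrary scalar S-integrable equation and finding all curves that occur. There are exactly five classes. Three of them start at order three and have curves of genus 0, 1 and 2. The other two start at order five and have curves of genus 0 and 1. In particular the Sawada--Kotera equation has an elliptic counterpart, which appears to be new, and no counterpart of higher genus. We write down this equation and its Lax pair.

As in \cite{LWZ1}, we work with derivations that commute with the total derivative and with the 1-forms dual to them. Our derivations come from the formal high frequency solutions of the linearized equation, introduced by Chen, Lee and Liu \cite{CLL}. We show that they generate a loop algebra. The resonance polynomials and the use of the Skolem--Mahler--Lech theorem come from the symbolic method of \cite{SW}. Loop algebras acting on known hierarchies go back to \cite{DJKM}, and the description of these hierarchies as flows on homogeneous spaces is due to Feigin and Frenkel \cite{FF} and, for arbitrary curves, to Ben-Zvi and Frenkel \cite{BZF}. Here that structure is derived from the symmetries alone, and the main point is to decide when the resulting flows are scalar equations.

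Sect.\,\ref{main} contains the definitions and the statements. In Sect.\,\ref{waves} and Sect.\,\ref{loop} we compute the commutators of the formal waves and identify the loop algebra. In Sect.\,\ref{curve} we construct the spectral curve and bound its genus. Sect.\,\ref{exist} shows that the five classes occur and treats the new equation. Some questions are collected in Sect.\,\ref{con}.

\section{Basic notions and main results}\label{main}

Let $\A$ be the ring of germs, at a fixed point of the infinite jet space, of holomorphic functions of finitely many of the variables $x,u=u_0,u_1,\dots$. For $F\in\A$ put
\[
D=\frac{\p}{\p x}+\sum_i u_{i+1}\frac{\p}{\p u_i},\qquad
\p_F=\sum_i D^i(F)\frac{\p}{\p u_i},\qquad
F_*=\sum_i\frac{\p F}{\p u_i}D^i .
\]
Recall that $F\in D\A$ if and only if $\delta F/\delta u=0$. We consider an equation
\begin{equation}\label{eq}
u_t=K(x,u,\dots,u_n),\qquad n\ge2,
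\end{equation}
with $\p K/\p u_n\neq0$ at the base point, and we put $\rho=(\p K/\p u_n)^{-1/n}$. A \emph{symmetry} is an element $S\in\A$ with $\p_KS=\p_SK$.

For a series $\chi=\sum_{j\ge-1}\rho_jk^{-j}\in\A((k^{-1}))$ with $\rho_{-1}=\rho$ and a pseudodifferential operator $P$, let $P[\chi]$ be the result of replacing $D$ by $D+\chi$ in $P$ and applying it to $1$. We call $\chi$ a \emph{wave series} if
\[
\p_K\chi=D\bigl(K_*[\chi]\bigr).
\]
It exists when there are symmetries of unbounded order (Lemma \ref{chi}). Its coefficients $\rho_j$ are the \emph{canonical densities}.

\begin{Def}
Equation \eqref{eq} is S-integrable if the orders of its symmetries are unbounded and the orders of the functions $\delta\rho_j/\delta u$ are unbounded.
\end{Def}

The second condition excludes equations such as the linear ones and the Burgers equation, cf.\ \cite[Definition 7]{HS}.

\begin{Def}
A covering of \eqref{eq} is obtained by adjoining finitely many variables and extending $D,\p_K$ to commuting derivations, so that $D$ has no nonconstant meromorphic first integrals. Two equations are B\"acklund equivalent if they have isomorphic coverings, where the isomorphism preserves $D$ up to a functional factor, and preserves the time derivation modulo $D$ up to a constant factor.
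\end{Def}

This includes contact and reciprocal transformations, differential substitutions and the introduction of potentials.

Two loop algebras will occur. For $h=2$ let $L=\mathfrak{sl}_2(\C((\zeta)))$, with $\deg\zeta=2$ and $z=\zeta$. For $h=6$ let
\[
L=\{Y\in\mathfrak{sl}_3(\C((\zeta)))\mid Y(\zeta)=-\eta\,Y(-\zeta)^T\eta\},\qquad \eta=E_{13}-E_{22}+E_{31},
\]
with $\deg\zeta=3$ and $z=\zeta^2$. In both cases $L$ is absolutely simple over $\C((z))$. It is graded by $\deg E_{ij}=j-i$, and subscripts such as $L_{>N}$ refer to this grading. Let $\Lambda=E_{21}+\zeta^{-1}E_{12}$, respectively $\Lambda=E_{21}+E_{32}+\zeta^{-1}E_{13}$. Then $L=\fa\oplus\fm$. Here the centralizer $\fa$ of $\Lambda$ has one basis vector in each degree prime to $h$, and $\fm=[\Lambda,L]$ has one in each degree.

A \emph{lattice} is a Lie subalgebra $\fL\subset L$ such that $\fL\cap L_{>N}=0$ and $\dim L/(\fL+L_{>N})<\infty$ for large $N$. The same notions are used over extensions of $\C$.

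\begin{Th}\label{th1}
For every S-integrable equation there is $h\in\{2,6\}$ with the following properties.
\begin{enumerate}
\item[\rm i)] An integer $m\ge2$ is the order of a symmetry if and only if it is prime to $h$.
\item[\rm ii)] After the potentials of the canonical densities are adjoined, $L$ acts by derivations. The subalgebra $\fa$ gives commuting symmetries, which span all symmetries modulo those of order $\le1$. The isotropy algebra $\fL$ at the generic point is a lattice.
\item[\rm iii)] There is a smooth projective complex curve $C$, with a point $\infty$ whose local field is $\C((z))$, such that the span of $\fL$ over the function field of $C$ is a form of $L$.
\end{enumerate}
\end{Th}

The \emph{spectral curve} $\Sigma$ is $C$ if $h=2$. If $h=6$, it is the double cover of $C$ over which this form becomes inner; this cover is branched at $\infty$. Our main result is the following.

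\begin{Th}\label{th2}
B\"acklund equivalent S-integrable equations have isomorphic triples $(h,\Sigma,\infty)$. A triple comes from a scalar S-integrable equation if and only if
\[
h=2,\quad g(\Sigma)\le2,\qquad\text{or}\qquad h=6,\quad g(\Sigma)\le1 .
\]
\end{Th}

To describe the last class, let $F$ be a nonsingular ternary cubic form, and write $F$ also for $F(x,u,1)$. Put
\[
\rho=(u_2/F)^{1/3},\qquad f'=\rho^{-1}Df,\qquad \gamma=F^{-1/3}\,(x,u,1).
\]
Then $F(\gamma)=1$ and $\det(\gamma,\gamma',\gamma'')=1$, so we can define $\kappa,\lambda,A,B\in\A$ by
\begin{equation}\label{AB}
\gamma'''=\kappa\gamma'+\lambda\gamma,\qquad F(s\gamma+\gamma')=s^3+3As+B .
\end{equation}

\begin{Th}\label{th3}
The fifth order equation
\begin{equation}\label{new}
u_t=F\rho\Bigl(\kappa'+\frac{33}{8}A'-\frac{27}{16}B\Bigr)
=-\frac13\Bigl(\frac{F}{u_2}\Bigr)^{5/3}u_5+\cdots
\end{equation}
is S-integrable. It has $h=6$, and its spectral curve is isomorphic to the cubic $F=0$.
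\end{Th}

The scaling symmetries of the KdV, Sawada--Kotera and Kaup--Kupershmidt equations give infinitely many automorphisms of $(\Sigma,\infty)$, so their spectral curves are rational. Hence none of them is B\"acklund equivalent to \eqref{new}.

\section{Formal waves and their commutators}\label{waves}

In this section we assume only that \eqref{eq} has symmetries of unbounded order.

\subsection{The wave series}
Linearizing $\p_KS=\p_SK$ gives $\p_KS_*-\p_SK_*=[K_*,S_*]$. Thus, if $S$ has order $m\ge2$, then $\p S/\p u_m$ is a constant multiple of $\rho^{-m}$. We normalize this constant to be 1 when convenient.

For any $\chi=\rho k+O(1)$ put $\Theta_S=S_*[\chi]$ and $e_S=\p_S\chi-D\Theta_S$, and write $S_*(D+\chi)=\Theta_S+\Theta_S'\circ D$. The operator $\Theta'_S=m\rho^{-1}k^{m-1}+\cdots$ is the linearization of $\Theta_S$ with respect to $\chi$. Therefore
\begin{equation}\label{zc}
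\p_S\Theta_K-\p_K\Theta_S=\Theta_K'(e_S)-\Theta_S'(e_K).
\end{equation}

Following \cite{BM}, we give $u_{n+i}$ the weight $i$ for $i>0$, and functions of order $\le n$ the weight $0$. A function has \emph{weight} $\le w$ if it is a polynomial in $u_{n+1},u_{n+2},\dots$ whose monomials have weight $\le w$. The derivations $D$ and $\p_K$ raise the weight by at most $1$ and $n$ respectively.

\begin{Lem}\label{chi}
{\rm(a)} A wave series exists, and it is unique up to substitutions $k\mapsto k+O(1)$ with constant coefficients.

{\rm(b)} For each symmetry $S$ we have $e_S=\phi_S\,\p_k\chi$ with $\phi_S\in\C[[k^{-1}]]$, and $\Theta_S=g_S(k)+O(k)$ with $g_S\in\C[k]$.

{\rm(c)} The density $\rho_j$ has weight $\le j+1$, and each symmetry has finite weight.
\end{Lem}

\begin{proof}
(a) Solve $\Theta_S=k^m$ recursively for $\chi$. Then $e_S=O(k)$, and \eqref{zc} gives $e_K=O(k^{n+1-m})$. If two series first differ by $fk^{-j}$, their $e_K$ differ by $-nD(f/\rho)k^{n-1-j}+\cdots$. Hence two series with $e_K=O(k^{-N})$ agree up to $O(k^{1-n-N})$ after a substitution. Now let $m\to\infty$.

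(b) Applying $D$ to \eqref{zc} gives $\p_Ke_S=D\Theta_K'(e_S)$. This linear equation is solved by $\p_k\chi$, and the leading coefficient of any solution lies in $\C\rho$. So $e_S=\phi_S\p_k\chi$ with $\phi_S\in\C((k^{-1}))$, say of degree $e$. Then $D\Theta_K=O(k)$ and $D\Theta_S=O(k^{\max(1,e)})$. Thus \eqref{zc} gives $e+n-1\le\max(1,e)$, whence $e\le0$.

(c) The identity $\p f/\p u_i=\sum_s(-D)^s\,\p(Df)/\p u_{i+1+s}$ shows, for $w\ge0$, that $f$ has weight $\le w$ if $Df$ has weight $\le w+1$. By induction, the coefficient of $k^{n-1-j}$ in $\Theta_K$ is $n\rho_j/\rho$ plus terms of weight $\le j+1$. Its total derivative $\p_K\rho_{j+1-n}$ has weight $\le j+2$. This proves the first claim. By (b), the functions $\p S/\p u_i$ with $i\ge2$ are differential polynomials in $\rho^{-1}$ and the $\rho_j$, which gives the second.
\end{proof}

\subsection{Two waves}
We use formal distributions $\sum_\mu a_\mu k^\mu$, $a_\mu\in\A$, in some of the variables $k_1,k_2,k_3$, with arbitrary integer exponents. Such a distribution is \emph{tame} if for some $d$ each $a_\mu$ has weight $\le d-\sum_i\mu_i$. It is then a sum of homogeneous components whose degrees are bounded above, so it has a degree and a leading component. It can be multiplied by Laurent series in the $k_i^{-1}$.

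A distribution is \emph{supported} on the zero set of a homogeneous ideal of Laurent polynomials if each component is killed by a power of the ideal. If this set consists of finitely many projective points, the distribution splits uniquely into parts supported at the points. A homogeneous polynomial that does not vanish at a point acts bijectively on the distributions supported there. We write
\[
\delta(s)=\sum_{j\in\mathbb Z}s^j,\quad \omega=e^{2\pi i/3},\quad k_{ij}=k_i+k_j,\quad q_{ij}=k_i^2+k_ik_j+k_j^2,\quad \Delta(k_i,k_j)=k_{ij}q_{ij}.
\]

Introduce symbols $\Psi_i=\Psi(k_i)$, and let $\Psi_{12}$, $\Psi_{123}$ denote their products. On tame multiples of these symbols we define derivations $D$, $\hat\p_S=\p_S-\sum_i\phi_S(k_i)\p_{k_i}$ and $\p_i$ by
\[
D\Psi_i=\chi(k_i)\Psi_i,\quad \hat\p_S\Psi_i=\Theta_S(k_i)\Psi_i,\quad
\p_iF=F_*\Psi_i,\quad \p_i\Psi_j=y(k_i,k_j)\Psi_i\Psi_j,
\]
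where $F\in\A$, $i\ne j$ and
\[
y(k,p)=\bigl(D^{-1}\circ\chi(p)_*\bigr)[\chi(k)].
\]
The derivation $\p_i$ is applied only to expressions without $k_i$. Note that $y$ has degree $\le1$ in $p$. By Lemma \ref{chi}(c), $y$ is tame and all these derivations preserve tameness.

The derivations $D$ and $\hat\p_S$ commute by Lemma \ref{chi}(b), and $\p_i$ commutes with $D$ by the definition of $y$. It also commutes with $\hat\p_S$. On $\A$ this is clear, and on $\Psi_j$ it is checked after applying $D$, whose leading term $\rho k_i$ is injective. Consequently the operators $\cL_S=\hat\p_S-S_*$ kill
\[
[\p_1,\p_2]u=c\,\Psi_{12},\qquad [[\p_1,\p_2],\p_3]u=J\,\Psi_{123},
\]
where $c=y(k_1,k_2)-y(k_2,k_1)$.

If $S$ has order $m\ge2$, the leading term of $-\cL_S$ is multiplication by
\[
G_m=\Bigl(\sum k_i\Bigr)^m-\sum k_i^m .
\]
By descending induction on the degree, a distribution killed by all $\cL_S$ is supported on the common zeros of these $G_m$.

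\begin{Lem}\label{split}
We have $c=c^0+c^q$, where $c^0$ is supported on $k_{12}=0$ and $c^q$ on $q_{12}=0$. Both $c^0\Psi_{12}$ and $c^q\Psi_{12}$ are killed by all $\cL_S$. The orders $m\ge2$ of symmetries are odd if $c^0\neq0$, and prime to $6$ if $c^q\ne0$.
\end{Lem}

\begin{proof}
Let $s\neq0,-1$ satisfy $(1+s)^m=1+s^m$ for infinitely many $m$. By the Skolem--Mahler--Lech theorem \cite{Le}, this holds along an arithmetic progression, say of difference $b$. Linear independence of distinct geometric progressions gives $s^b=(1+s)^b=1$, so $s=\omega^{\pm1}$. This yields the splitting, which the operators $\cL_S$ respect. The last assertion holds because $G_m$ kills the leading components.
\end{proof}

\begin{Lem}\label{sigma}
If $c^0\ne0$, the parameter $k$ can be chosen so that $k_{12}c^0=0$. Then $\Theta_S(k)+\Theta_S(-k)=O(1)$ for all $S$.
\end{Lem}

\begin{proof}
Let $d=\deg c^0$, fix $N$, and let $k_{12}^\mu$ kill the first $N$ components of $c^0$. The operator $D-\rho k_{12}$ does not raise the degree. Hence $S_*=\sum_{a\le m}k_{12}^aR_a$, where the $R_a$ commute with $k_{12}$ and do not raise the degree. For $m\ge N+\mu$ the equation $\cL_S(c^0\Psi_{12})=0$ therefore gives
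\[
\deg\bigl((g_S(k_1)+g_S(k_2))\,c^0\bigr)\le d+m-N .
\]
Let $\sigma_S(k)=-k+O(1)$ be the involution defined by $g_S(\sigma_S)=-g_S$. The quotient of $g_S(k_1)+g_S(k_2)$ by $k_2-\sigma_S(k_1)$ has leading form $(k_1^m+k_2^m)/k_{12}$, which is nonzero at $k_{12}=0$. So $(k_2-\sigma_S(k_1))c^0$ has degree $\le d+1-N$.

It follows that the $\sigma_S$ converge, as $m\to\infty$, to an involution $\sigma$ with $(k_2-\sigma(k_1))c^0=0$. All our constructions are compatible with substitutions, and we take $(k-\sigma(k))/2$ as the new parameter. Then every term of $\cL_S(c^0\Psi_{12})$ other than $(\Theta_S(k_1)+\Theta_S(-k_1))c^0\Psi_{12}$ has degree $\le d$, which gives the last claim.
\end{proof}

From now on we assume that $k_{12}c^0=0$.

\subsection{Three waves}
We have $J=\theta-\pi$, where
\[
\theta\,\Psi_{12}=\p_1\bigl(y(k_2,k_3)\Psi_2\bigr)-\p_2\bigl(y(k_1,k_3)\Psi_1\bigr),\qquad
\pi\,\Psi_{123}=\p_3(c\,\Psi_{12}).
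\]
The distribution $\pi$ has bounded degree in $(k_1,k_2)$. The distribution $\theta$ has degree $\le1$ in $k_3$ and satisfies
\begin{equation}\label{Dtheta}
D(\theta\,\Psi_{12})=\chi(k_3)_*(c\,\Psi_{12}).
\end{equation}
The coefficient of each power of $k_3$ in $\theta$ and in $\pi$ is supported on $\Delta(k_1,k_2)=0$. Splitting these coefficients as in Lemma \ref{split}, we write $J=J^0+J^q$, and similarly for $\theta$ and $\pi$. Both parts of $J\Psi_{123}$ are killed by all $\cL_S$.

Let $\cP$ be the pseudodifferential operator with $\cP[\chi]=k$. Any pseudodifferential operator $P$ is recovered from $P[\chi]$ by substituting $\cP$ for $k$, with the coefficients on the left. These operators act on $Z=c^q\Psi_{12}$, since $k_{12}$ is invertible on its support, and $\cP-k_{12}$ does not raise the degree. For a tame $a(k,p)$ we have
\begin{equation}\label{taylor}
a(\cP,k_3)Z=\sum_{s\ge0}\frac1{s!}(\p_k^sa)(k_{12},k_3)\,(\cP-k_{12})^sZ .
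\end{equation}

\begin{Lem}\label{Jq}
We have $J^q\Psi_{12}=c(\cP,k_3)Z$. In particular, $J^q$ is supported on $q_{12}=\Delta(k_{12},k_3)=0$.
\end{Lem}

\begin{proof}
By \eqref{Dtheta}, $\theta^q\Psi_{12}=y(\cP,k_3)Z$, so we may assume that $c^q\neq0$. Since $y(k,p)-c(k,p)=y(p,k)$ has degree $\le1$ in $k$, the difference $R$ of the two sides has bounded degree in $(k_1,k_2)$. Thus the exponents of $k_3$ are bounded below in each component of $R$.

Take two different orders $m,m'\ge5$ of symmetries that are congruent modulo $6$. Near the point $(1:\omega:0)$ put $k_2=\omega k_1e^a$ and $k_1+k_2+k_3=-\omega^2k_1e^b$. Then
\[
-k_1^{-m}G_m=m(\omega^ma+\omega^{2m}b)+\tfrac12m^2(\omega^ma^2+\omega^{2m}b^2)+\cdots .
\]
The quadratic form does not vanish on the kernel of the linear one. So $G_m=0$ and $G_{m'}=0$ are different smooth germs, and the same holds at $(1:\omega^2:0)$. Hence the ideal $(G_m,G_{m'})$ contains $k_3^N\Phi$ for a homogeneous polynomial $\Phi$ that is nonzero at both points.

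Each component of $R$ is therefore killed by a power of $\Phi\,\Delta(k_{12},k_3)$. Its lowest coefficient in $k_3$ is killed by a power of $\Phi(k_1,k_2,0)k_{12}$ and by a power of $q_{12}$. These are coprime, so $R=0$.
\end{proof}

\begin{Lem}\label{J0}
We have $J^0=t(k_1,k_3)\,\delta(-k_2/k_1)$, where $t(k,p)$ is odd in $k$ and supported on $p^6=k^6$. Let $t^\epsilon$ be its part at $p=\epsilon k$. Then $(p\mp k)t^{\pm1}=0$. The other four parts vanish if $c^q=0$. If $c^q\ne0$, their leading components are $\beta_\epsilon k^{2d}\delta(p/\epsilon k)$, where $d=\deg c^q$ and $\beta_\epsilon=\beta_{\epsilon^{-1}}\neq0$.
\end{Lem}

\begin{proof}
We have $k_{12}\pi^0=0$, and $D(k_{12}\theta^0\Psi_{12})=0$ by \eqref{Dtheta}. So $J^0$ is supported on $k_{12}=0$. By the Jacobi identity the sum of the cyclic permutations of $J^0+J^q$ vanishes. Hence $J^0$ is also supported on $q_{12}\Delta(k_1,k_3)\Delta(k_2,k_3)=0$.

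The distribution $k_{12}J^0=k_{12}\theta^0$ has degree $\le1$ in $k_3$. In each of its components, the highest coefficient in $k_3$ is killed by powers of $q_{12}$ and of $k_{12}$. Thus $k_{12}J^0=0$. This gives the form of $J^0$, because $\Delta(k,p)\Delta(-k,p)=p^6-k^6$. Oddness follows from the antisymmetry of $J$ in $k_1,k_2$.

Now take the parts of the Jacobi identity at single points. At $(1:-1:-1)$ only $J^0(k_3,k_1,k_2)$ and $J^0(k_1,k_2,k_3)$ contribute. So $(p-k)t^1=0$, and $(p+k)t^{-1}=0$ by oddness. At $(1:\omega^{\pm1}:-1)$ only $J^0(k_3,k_1,k_2)$ and $J^q(k_1,k_2,k_3)$ contribute. Since $c^0(\cP,k_3)Z$ is supported on $k_{12}+k_3=0$, Lemma \ref{Jq} gives at these two points
\begin{equation}\label{tcc}
t(k_3,k_2)\,\delta(-k_1/k_3)\,\Psi_{12}=-c^q(\cP,k_3)Z .
\end{equation}

Suppose that $c^q\ne0$, with leading component $\bar c$. By \eqref{taylor}, $c^q(\cP,k_3)Z$ has degree $\le2d$, and its component of degree $2d$ is $\bar c(k_{12},k_3)\bar c(k_1,k_2)$. Let $a$ be minimal such that $(k_2-\omega k_1)^a$ kills the part of $\bar c$ at $k_2=\omega k_1$. Multiply the product by $(k_2-\omega k_1)^{a-1}$. At $(1:\omega:-1)$ the result is a nonzero multiple of $\delta(k_2/\omega k_1)\,\bar c(-\omega^2k_1,k_3)$, and the least power of $k_{13}$ that kills it is the $a$-th. By \eqref{tcc} we must have $a=1$. Antisymmetry now gives
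\[
\bar c=\beta\bigl(k_1^d\,\delta(k_2/\omega k_1)-k_2^d\,\delta(k_1/\omega k_2)\bigr),\qquad 0\ne\beta\in\A .
\]
The parts of $\bar c(k_{12},k_3)\bar c(k_1,k_2)$ at the two points are then
\[
(-\omega^2)^d\beta^2k_1^{2d}\,\delta(k_2/\omega^{\pm1}k_1)\,\delta(-k_3/k_1).
\]
This proves the claim for $\epsilon=-\omega^{\pm1}$, and oddness gives it for $\epsilon=\omega^{\pm1}$.
\end{proof}

We shall use repeatedly that a nonzero distribution supported on $p^6=k^6$ has unbounded degree in each variable.

\begin{Lem}\label{Sint}
The equation is S-integrable if and only if $t\neq0$.
\end{Lem}

\begin{proof}
Let $\theta_j$ be the coefficient of $k_3^{-j}$ in $\theta$. Suppose that the $\delta\rho_j/\delta u$ have bounded order. Then $\rho_j=\tilde\rho_j+Df_j$ with $\tilde\rho_j$ of bounded order. The contribution of $\tilde\rho_j$ to $\theta_j^0\Psi_{12}$ has degree bounded independently of $j$, and so does the contribution $f_{j*}(c^0\Psi_{12})$ of $Df_j$. Thus $t$ has bounded degree in $k$, so $t=0$.

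Conversely, let $t=0$. Then $c^q=0$ and $\theta=\pi$, so the degrees of the $\theta_j$ are bounded. Write $\rho_{j*}=D\circ P+f$, where $f=\delta\rho_j/\delta u$ has order $s$. Then
\[
\theta_j\Psi_{12}=P(c^0\Psi_{12})+(\p_1P)\Psi_2-(\p_2P)\Psi_1+\p_1D^{-1}(f\Psi_2)-\p_2D^{-1}(f\Psi_1).
\]
If $s>\deg y+1$, the component of degree $s-1$ of the fourth term is a nonzero multiple of $k_1^s/(k_1+k_2)$, expanded in powers of $k_1/k_2$. In the other terms of this degree the exponents of $k_2$ are bounded below. Hence $\deg\theta_j\ge s-1$, and $s$ is bounded.
\end{proof}

For the rest of this section and in the next two, the equation is S-integrable. We put $h=2$ if $c^q=0$, and $h=6$ otherwise.

\begin{Prop}\label{flows}
There are $E=e(k_1)\delta(-k_2/k_1)\Psi_{12}$ with $DE=0$, a series $S(k)=\sum S_lk^l\in\A((k^{-1}))$, and a distribution $T(k,p)$ with constant coefficients, such that
\begin{equation}\label{ST}
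c^0\Psi_{12}=S(k_1)E,\qquad t=e(k)\,T,\qquad S(k)_*[\chi(p)]=-T(k,p)+O(p).
\end{equation}
The $S_l$ are commuting symmetries with $\phi_{S_l}=0$. Each $m\ge2$ prime to $h$ is the order of one of them, and no other $m\ge2$ is the order of a symmetry.
\end{Prop}

\begin{proof}
If $c^0=0$, then $J^0=\theta^0$, so $t$ has bounded degree in $p$ and vanishes. Thus $c^0\ne0$. For $Y=J^0\Psi_{12}$ the equation $\cL_S(Y\Psi_3)=0$ reads
\[
\Theta'_S(k_3)(DY)=\hat\p_SY .
\]
By Lemma \ref{sigma}, $D$ and $\hat\p_S$ do not raise the degree of multiples of $\Psi_{12}$ killed by $k_{12}$. So $\deg DY\le\deg Y-m+1$. Letting $m\to\infty$ gives $DY=0$, and then $\hat\p_SY=0$.

A nonzero coefficient of $t$ with respect to $p$ now has logarithmic derivative $-\chi(k)-\chi(-k)$. The variational derivative of this series vanishes, so it equals $Df$ with $f=\sum_{j\ge0}f_jk^{-j}$ and $f_j$ of weight $\le j$. Put $e=\exp f$ and define $S(k)$ and $T$ by the first two formulae in \eqref{ST}. Then $T$ is constant, and $\p_SE=0$ whenever $\phi_S=0$. Hence $S(k)$ commutes with every such $S$, in particular with $K$.

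From $D\p_3E=0$ we get $\p_3E=0$, and therefore
\begin{equation}\label{theta0}
\theta^0\Psi_{12}=\bigl(S(k_1)_*[\chi(k_3)]+T(k_1,k_3)\bigr)E .
\end{equation}
This gives the last formula in \eqref{ST}. Together with \eqref{Dtheta} it gives $\phi_{S_l}=0$, so the $S_l$ commute.

By Lemma \ref{J0} the leading component of $T$ is $\sum_ma_mk^{r-m}p^m$, where
\[
a_m=\bigl(1-(-1)^{r+m}\bigr)\bigl(a+a'(\omega^m+\omega^{-m})\bigr),\qquad (a,a')\ne(0,0),
\]
and $a'=0$ if $h=2$. If $m\ge2$ and $a_m\ne0$, then $S_{r-m}$ has order $m$ by \eqref{ST}. By Lemma \ref{split}, $r$ must be even, and $a+2a'=0$ if $h=6$. Thus $a_m\neq0$ exactly when $m$ is prime to $h$.
\end{proof}

\begin{Lem}\label{tau}
Let $h=6$, and let $Z'$ be the part of $c^q\Psi_{12}$ at $k_2=\omega k_1$. After an odd substitution of $k$ we have $(k_2-\omega k_1)Z'=0$ and $DZ'=\chi(-\omega^2k_1)Z'$. Moreover, $g_S(k)+g_S(\omega k)+g_S(\omega^2k)=O(k)$ for $S=S_l$.
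\end{Lem}

\begin{proof}
Put $\Phi_S=g_S(k_1)+g_S(k_2)-g_S(k_0)$, and let $k_0$ act as $\cP$. The equation $\cL_SZ'=0$ gives $\deg\Phi_SZ'\le\deg Z'+1$.

Take $S,S'$ among the $S_l$, of orders $m\equiv1$ and $m'\equiv5$ modulo $6$. At $(k_1,k_2,k_0)=(1,\omega,-\omega^2)$ the leading forms of $\Phi_S,\Phi_{S'}$ vanish. Their gradients in $(k_2,k_0)$ are proportional to $(1,-1)$ and $(1,-\omega)$, so they are independent. Thus $\Phi_S=\Phi_{S'}=0$ has a unique solution $k_2=\tau(k_1)$, $k_0=-\tilde\tau(k_1)$ with $\tau=\omega k+O(1)$ and $\tilde\tau=\omega^2k+O(1)$.

Write $\Phi_S,\Phi_{S'}$ as combinations of $k_2-\tau$ and $k_0+\tilde\tau$. By Cramer's rule, $(k_2-\tau)Z'$ and $(\cP+\tilde\tau)Z'$ have degree $\le\deg Z'+2-\min(m,m')$. So $\tau,\tilde\tau$ converge as $m,m'\to\infty$, and for the limits both expressions vanish.

The limits form the unique pair with these leading terms such that $g_S(k)+g_S(\tau)+g_S(\tilde\tau)=O(k)$ for all $S=S_l$. Substituting $-k$ and $\tau^{-1}(k)$ for $k$, uniqueness shows that $\tau$ is odd, $\tilde\tau=\tau^{-1}$ and $\tau^3=\mathrm{id}$. In the parameter $(k+\omega^2\tau+\omega\tilde\tau)/3$ we have $\tau=\omega k$. The formula for $DZ'$ follows from $D=\chi(\cP)$.
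\end{proof}

\section{The loop algebra and its isotropy lattice}\label{loop}

By Proposition \ref{flows}, $\chi(k)+\chi(-k)$ is a logarithmic derivative. By Lemma \ref{tau}, so is $\chi(k)+\chi(\omega k)-\chi(-\omega^2k)$ when $h=6$. Hence $\rho_j\in D\A$ unless $j$ is prime to $h$.

Choose among the $\rho_j$ a basis $\{\rho_a\}$ of their span modulo $D\A$, and adjoin variables $w_a$ with $Dw_a=\rho_a$. Then $\chi=Dw(k)$ for a series $w(k)=\tilde xk+O(1)$ in which $w_a$ is the coefficient of $k^{-a}$. Let $\Bbbk$ be an algebraic closure of the field of meromorphic germs in $x,u_i,w_a$. Let $\Omega$ be the $\Bbbk$-span of the contact forms
\[
\alpha_i=du_i-u_{i+1}dx,\qquad \beta_a=dw_a-\rho_a\,dx .
\]
Extend $\p_i$ by $\p_iw_a=D^{-1}\p_i\rho_a$. This is consistent with setting $\Psi(k)=e^{w(k)}$.

No nonzero form in $\Omega$ vanishes on $\p_1$. Indeed, such a form gives a relation $\sum p_iD^i+\sum q_aD^{-1}\circ\rho_{a*}=0$. Its negative part gives $\sum q_aD^j(\delta\rho_a/\delta u)=0$ for all $j$, and the Wronskians of the $\delta\rho_a/\delta u$ are nonzero. In particular $\ker D=\C$ on $\Bbbk$, since $Df=0$ implies $df\in\Omega$ and $\p_1f=0$.

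Put $\cD=\rho^{-1}D$. The map $\p\mapsto\p-\p(\tilde x)\cD$ is a Lie algebra homomorphism on the derivations that commute with $D$, and it does not change the values of contact forms. Applying it to $\p_1$ and removing the factor $e^{k_1\tilde x}$, we obtain derivations $V_j$ of $\Bbbk$, with generating series $V(k)=\sum_jV_jk^j$. They satisfy $V_j\tilde x=0$ and $[\cD,V(k)]=-kV(k)$, and any given function is killed by $V_j$ for large $j$.

\begin{Prop}\label{action}
After $V(k)$ is multiplied by an element of $\C((k^{-1}))^\times$, the $V_j$ generate an action of $L$. Here $V_j$ spans $\fm_j$. For $l$ prime to $h$, the space $\fa_l$ is spanned by a derivation $X_l$ such that $\alpha_0(X_l)$ is a symmetry, of order $-l$ if $l\le-2$. For large $l$ we have $\alpha_0(X_l)=0$, and $X_lw(p)$ is a nonzero constant multiple of $p^{-l}$.
\end{Prop}

\begin{proof}
Since $k_{12}c^0=k_{12}\theta^0=0$, the part of $[\p_1,\p_2]$ at $k_{12}=0$ is a multiple of $\delta(-k_2/k_1)$. Its other parts, and the commutator of this part with $\p_3$, are determined by their values on $u$, because $D$ is injective on the distributions concerned. Proposition \ref{flows}, Lemma \ref{tau} and $\ker D=\C$ therefore give
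\begin{align*}
[V(k_1),V(k_2)]&=\delta(-k_2/k_1)X(k_1)+\bigl(b(k_1)\delta(k_2/\omega k_1)-b(k_2)\delta(k_1/\omega k_2)\bigr)V(k_{12}),\\
[X(k),V(p)]&=T(k,p)V(p).
\end{align*}
Here $e$ is normalized by $e(k)\Psi(k)\Psi(-k)=1$, the series $X(k)=\sum X_lk^l$ is odd, and $\alpha_0(X(k))=S(k)$. The series $b\in\C((k^{-1}))$ is zero exactly when $h=2$.

By Lemma \ref{J0} and the Jacobi identity at $(1:\omega^{\pm1}:-1)$, we have $T=\sum_{\epsilon^h=1}t_\epsilon(k)\delta(p/\epsilon k)$, where for $h=6$
\[
t_\omega(k)=b(k)b(-\omega^2k),\qquad t_{\omega^2}(k)=b(\omega^2k)b(-k).
\]
By \eqref{ST} and Lemma \ref{sigma}, $T(k,p)+T(k,-p)$ has bounded degree in $p$, so it vanishes. Thus $t_{-\epsilon}=-t_\epsilon$, the $t_\epsilon$ are even, and the $X_l$ commute by the Jacobi identity. In the same way Lemma \ref{tau} gives $t_1+t_\omega+t_{\omega^2}=0$ for $h=6$.

Multiplying $V(k)$ by $a(k)$ multiplies $t_\epsilon$ by $a(k)a(-k)$, and $b$ by $a(k)a(\omega k)/a(-\omega^2k)$. For $h=2$ we can thus achieve $t_1=-2$. For $h=6$ we can achieve $b=1+O(k^{-1})$ and remove from $\log b$ all powers $k^j$ with $j$ not prime to 6, since $1+\omega^j-(-\omega^2)^j\ne0$ for these. The remaining powers are absent because $t_\omega$ is even, so $b=1$. The Jacobi identity at $(1:\omega:\omega^2)$ then gives $X(k)+X(\omega k)+X(\omega^2k)=0$.

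In both cases $t_\epsilon=-(\epsilon+\epsilon^{-1})$. The relations are now the multiplication table of $\mathfrak{sl}_2$ or $\mathfrak{sl}_3$ in root vectors $V(\epsilon k)$, $\epsilon^h=1$, which are permuted cyclically by an automorphism of order $h$. This is the principal realization of $L$ \cite[Chapters 8 and 14]{Kac}. The remaining claims follow from \eqref{ST} and \eqref{theta0}.
\end{proof}

We now extend the coefficients of $L$ to $\Bbbk$. Let $\fL\subset L$ be the space of elements that act as the zero derivation. It is a Lie subalgebra for the $\Bbbk$-linear bracket. For $v\in L$ with constant coefficients it is preserved by
\[
\nabla_v\xi=v(\xi)+[v,\xi],
\]
where $v(\xi)$ denotes differentiation of the coefficients. It is also preserved by the analogous operator for $\cD$.

We identify $Y\in L$ with the functional $v\mapsto\Res\tr(Yv)\,d\zeta/\zeta$. Then $\Omega$ embeds in $L$, and $\fL$ and $\Omega$ are the annihilators of each other.

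Let $\fp$ be the subalgebra of elements of $L$ that are regular at $\zeta=0$. It contains $L_{>0}$ with codimension 2. For a lattice put
\[
\ind\fL=\dim(\fL\cap\fp)-\dim L/(\fL+\fp).
\]
Let $n_0=3$ if $h=2$ and $n_0=5$ if $h=6$. The next proposition is the source of the bound on the genus.

\begin{Prop}\label{index}
The algebra $\fL$ is a lattice. If $d$ is the degree of $\alpha_0(V(k))$, then
\[
\ind\fL\ge d\ge-n_0 .
\]
If $d=-n_0$, then $\alpha_0$ vanishes on $L_{>-n_0}$.
\end{Prop}

\begin{proof}
The series $\alpha_i(V(k))$ has degree $d+i$. For large $N$ the $\alpha_i$ vanish on $\fa_{>N}$, so an element of $\fL\cap L_{>N}$ has no component in $\fm$. It is then zero, since $\fa_{>N}$ acts faithfully on $w(p)$.

A form that vanishes on $L_{>N}$ contains $\beta_a$ only for $a\le N$. The combinations of the $\alpha_i$ that vanish on $L_{>N}$ form a space of dimension $N-d+1$. Therefore
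\[
\dim L/(\fL+L_{>N})\le N-d+1+\dim\fa_{[-1,N]}=2-d+\dim L_{[1,N]} .
\]
The left hand side equals $2-\ind\fL+\dim L_{[1,N]}$, so $\ind\fL\ge d$.

The series $\chi$ is also a wave series for the symmetry $\alpha_0(X_{-n_0})$ of order $n_0$. Lemma \ref{chi}(c) for this symmetry shows that $\rho_j$ has order $\le n_0+j+1$. Hence $\deg c\le\deg y\le n_0$. The factor by which $V(k)$ was multiplied has degree $d$, so $\alpha_0(X(k))$ has degree $\le2d+n_0$. Since $\alpha_0(X_{-n_0})\ne0$, we get $d\ge-n_0$, together with the last assertion.
\end{proof}

\begin{Lem}\label{generic}
Let $\mathfrak N\subset L$ be a subspace that is preserved by all $\nabla_v$ and satisfies $\mathfrak N\cap L_{>N}=0$. Then $\mathfrak N\cap\fa=0$.
\end{Lem}

\begin{proof}
Let $\xi\in\mathfrak N\cap\fa$. For large $j$ the element $V_j(\xi)+[V_j,\xi]$ lies in $\mathfrak N\cap L_{>N}$, so it is zero. Its component in $\fm$ is $[V_j,\xi]$, whence $\xi=0$.
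\end{proof}

\section{The spectral curve and its genus}\label{curve}

\subsection{Construction and invariance}
For untwisted loop algebras, the passage from a lattice to a curve goes back to Ostapenko \cite{Os}.

\begin{proof}[Proof of Theorem \ref{th1}]
Parts i) and ii) follow from Propositions \ref{flows}, \ref{action} and \ref{index}.

The lattice $\fL$ spans $L$ over $\Bbbk((z))$. By Burnside's theorem, the unital $\Bbbk$-algebra $U$ generated by $\ad\fL$ spans $\operatorname{End}L$ over this field. So $U$ is a prime ring with a polynomial identity, and its center lies in $\Bbbk((z))$. Let $\mathcal K$ be the fraction field of the center. By the Posner--Rowen theorem \cite{Ro}, $\mathcal KU$ is a finite-dimensional central simple $\mathcal K$-algebra. Hence $\mathcal KU\otimes_{\mathcal K}\Bbbk((z))=\operatorname{End}L$, and $\fg=\mathcal K\fL$ is a $\mathcal K$-form of $L$.

The ring $R=\{f\in\Bbbk((z))\mid f\fL\subset\fL\}$ has fraction field $\mathcal K$, which is not $\Bbbk$ because $\dim\fL=\infty$. Since $\fL\cap L_{>N}=0$, each $f\in R\setminus\Bbbk$ has a pole, say of order $s$. Then $\fL$ is a free $\Bbbk[f]$-module of rank $s\dim_{\mathcal K}\fg$. So $R$ is free of rank $s$ over $\Bbbk[f]$, and its pole orders take all residues modulo $s$. Thus $\mathcal K$ is the function field of a curve $C$ with a point $\infty$ whose local field is $\Bbbk((z))$, and the normalization of $R$ is $\mathcal O(C\setminus\infty)$.

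For $h=6$, the values $\tr\xi^3$ with $\xi\in\fL$ span a finitely generated $R$-module $R'\subset\Bbbk((\zeta))$ of rank one. It generates the function field of $\Sigma$ over $\mathcal K$.

The spaces $R$ and $R'$ are preserved by $\cD$, and the valuations of their nonzero elements are bounded above. Each has a unique reduced echelon basis. The derivative of a basis element contains none of the leading exponents, so it is zero. Since $\ker\cD=\C$, the curves $C$ and $\Sigma$ are defined over $\C$.
\end{proof}

\begin{Rem}\label{complete}
By Steinberg's theorem $\fg$ is quasi-split, so it is determined by the cover $\Sigma\to C$. Any two lattices with the same $\fg$ are commensurable, that is, their intersection has finite codimension in each. Conversely, commensurable lattices have the same $\fg$, since the degree of $f\in R$ equals the order of its pole. Thus the spectral data determine $\fL$ up to commensurability and automorphisms of $L$.
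\end{Rem}

\begin{Prop}\label{inv}
B\"acklund equivalent S-integrable equations have isomorphic triples $(h,\Sigma,\infty)$.
\end{Prop}

\begin{proof}
We mark the objects of the second equation by a bar. The derivation $\p_1$ has a unique extension to the common covering that commutes with $D$, since the linear system for its values on the new variables has leading term $\rho k$. By uniqueness the extension commutes with $\p_K$.

Write $\bar\alpha_0(\p_1)=a(k)\Psi(k)$. Here $a\ne0$, because the $\bar\alpha_i$ span a subspace of finite codimension in the contact forms, while the $\alpha_i(\p_1)$ are linearly independent. So $(\chi+D\log a)/D\bar x$ satisfies the equation of a wave series for $\bar K$. The uniqueness argument of Lemma \ref{chi} identifies it with $\bar\chi$, up to a change of parameter. After the potentials are adjoined, $V(k)$ and $\bar V(k)$ therefore have a common lift, up to a constant factor, to a space that has finite-dimensional fibres over both of their spaces.

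The completed Lie algebra generated by the lifts maps onto $L$ and onto $\bar L$. The kernel of the first map consists of vector fields tangent to finite-dimensional fibres. Its image is an ideal of the simple algebra $\bar L$, which has infinite-dimensional orbits, so this image is zero. By symmetry we get $L\cong\bar L$. The isotropy algebra of the lifted action maps onto a subspace of finite codimension in both $\fL$ and $\bar\fL$. So these lattices are commensurable.
\end{proof}

\subsection{The bound on the genus}
We recall some facts from Bruhat--Tits theory \cite{BT}. At a point of $C$ with local parameter $z$, a finitely generated $\Bbbk[[z]]$-subalgebra of full rank in the completion of $\fg$ has a bounded automorphism group. It therefore lies in a maximal parahoric subalgebra $\mathfrak q$. The dual of $\mathfrak q$ under the Killing form is $z^{-1}\mathfrak q^+$, where $\mathfrak q^+$ is the pronilpotent radical. At a point where $\fg$ splits, $\mathfrak q$ is self-dual. At a branch point of $\Sigma\to C$ there are two types of $\mathfrak q$. For both, $\dim\mathfrak q/\mathfrak q^+=3$, so $\mathfrak q$ has codimension 5 in its dual, and the eigenvalues of elements of $\mathfrak q^+$ have valuation $\ge1/4$.

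Thus $\fL\subset\Gamma(C\setminus\infty,\mathcal G)$ for a bundle $\mathcal G$ of maximal parahoric subalgebras that equals $\fp$ at $\infty$. The index of the larger lattice is the Euler characteristic of $\mathcal G$. Proposition \ref{index} and the Riemann--Roch theorem give
\begin{equation}\label{RR}
-3\le\ind\fL\le3-3g(C)\quad(h=2),\qquad
-5\le\ind\fL\le8-8g(C)-\tfrac52r\quad(h=6),
\end{equation}
where $r$ is the number of branch points, a positive even number. So $g(\Sigma)\le2$ for $h=2$. For $h=6$ the pair $(g(C),r)$ is $(0,2)$, $(0,4)$ or $(1,2)$, and $\Sigma$ has genus $0$, $1$ or $2$ respectively.

It remains to exclude the last case. We shall show that a multiple of the contact form would lie in one fibre of the Hitchin map. The argument by which Laumon and Faltings prove that such fibres are isotropic \cite{Fa,La} then makes this form closed.

\begin{Prop}\label{excl}
The case $h=6$, $g(C)=1$, $r=2$ does not occur.
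\end{Prop}

\begin{proof}
In this case equality holds in \eqref{RR}. Hence $\fL=\Gamma(C\setminus\infty,\mathcal G)$ and $d=-5$. By Serre duality, $\alpha_0=Y\,d\zeta/\zeta$ is a regular differential on $C\setminus\infty$ with values in the dual of $\mathcal G$. By Proposition \ref{index}, $Y\in L_{\ge5}$. Let $o$ be the second branch point.

\emph{Step 1: the invariants of $\alpha_0$ at $\infty$.} We have $d\alpha_0=dx\wedge\alpha_1$, and both $\alpha_0$ and $\alpha_1$ vanish on $V_{-3}$ and $V_{-2}$. So $\alpha_0([V_{-3},V_{-2}])=0$. The spaces $L_{-3}$ and $L_{-2}$ are spanned by $\zeta^{-1}\operatorname{diag}(1,-2,1)$ and $\zeta^{-1}(E_{12}-E_{23})$. Thus $\alpha_0$ vanishes on
\[
H=L_{\ge-4}\oplus\Bbbk\,\zeta^{-2}(E_{12}+E_{23}).
\]
Since $\dim H/\fp=5=-\ind\fL$ and $\fL+H\ne L$, there is a nonzero $\xi\in\fL\cap H$.

The $\alpha_i$ vanish on $\fa_{\ge-4}$ and separate the elements of $\fm_{\ge-4}$. By Lemma \ref{generic} we get $\fL\cap L_{\ge-4}=0$. So we may assume that $\xi=\zeta^{-2}(E_{12}+E_{23})+\cdots$.

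Apply $\alpha_0$ to $\nabla_v\xi\in\fL$. As $v(\xi)\in H$, we obtain $\alpha_0([v,\xi])=0$ for all $v$, that is, $[\xi,Y]=0$. The matrix $\xi$ is regular, so with $t_i=\tr\xi^i$ we can write
\[
Y=a\,\xi+b\,(\xi^2-t_2/3),\qquad \tr Y^2=a^2t_2+2ab\,t_3+b^2t_2^2/6 .
\]
The two matrices on the right have degrees $-5$ and $-10$, which differ modulo $3$. Hence $a=O(\zeta^4)$ and $b=O(\zeta^5)$.

The series $t_2$ is even, $t_3$ is odd, and the leading term of $\xi$ is nilpotent. So $t_2=O(\zeta^{-2})$ and $t_3=O(\zeta^{-3})$. The leading term of $Y$ is a multiple of $\zeta E_{13}$, which is nilpotent too. We conclude that
\[
\tr Y^2=O(\zeta^6),\qquad \tr Y^3=O(\zeta^7).
\]

\emph{Step 2: the invariants are constant.} Let $\varpi$ be a nonzero holomorphic differential on the elliptic curve $C$. The function $\tr\alpha_0^2/\varpi^2$ vanishes at $\infty$, and its only possible pole is a simple one at $o$. So it is zero.

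The function $\tr\alpha_0^3/\varpi^3$ on $\Sigma$ is odd under the involution and regular outside $o$. In the valuations of $C$ it has order $\ge1/2$ at $\infty$ and $\ge-3/2$ at $o$. Such functions are the sections of a line bundle of degree one on $C$, so they form a one-dimensional space defined over $\C$. Therefore some multiple $\alpha$ of $\alpha_0$ by an element of $\Bbbk^\times$ has its characteristic polynomial defined over $\C$.

\emph{Step 3: $\alpha$ is closed.} Replace the stalk of $\mathcal G$ at $\infty$ by $L_{\ge0}$. Filter the fibres at $\infty$ and $o$ by the pronilpotent radicals and their lower central series. Then $\ad\alpha$ has at most simple poles, located at these points, and its residues strictly raise the filtrations.

Let $v\in L$ have constant coefficients, and regard it as a derivation of $\Bbbk$. Choose a rational lift $\nabla$ of $v$ to $\mathcal G$, and at each point $p$ a local lift $\nabla^p$ preserving the filtration. The sum
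\[
\sum_p\Res_p\tr\bigl(\ad\alpha\circ(\nabla-\nabla^p)\bigr)
\]
does not depend on these choices. Take $\nabla=\nabla^p=\nabla_v$ for $p\neq\infty$, and let $\nabla^\infty$ differentiate the coefficients. Then the sum is a fixed nonzero multiple of $\alpha(v)$.

Now pull back to a finite cover $\tilde C$, defined over $\C$, on which the eigenvalues $\mu_i$ of $\ad\alpha$ are single-valued. They are holomorphic differentials, because the residues are nilpotent. Choose an $\ad\alpha$-invariant complete flag of subbundles, with successive quotients $N_i$. Two filtrations of a vector space have a common adapted basis, so all the lifts can be chosen to preserve this flag as well.

The sum, multiplied by the degree of the cover, then becomes $\sum_i\langle\mu_i,v(N_i)\rangle$. Here $v(N_i)\in H^1(\tilde C,\mathcal O)\otimes\Bbbk$ is the derivative of the $\Bbbk$-point $N_i$ of $\operatorname{Pic}\tilde C$. So $\alpha$ agrees on $L$ with the pullback of a translation invariant form on $(\operatorname{Pic}\tilde C)^8$, and such a form is closed. Hence
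\[
\alpha([v,v'])=v\,\alpha(v')-v'\alpha(v).
\]
For $v=X_{-1}$ and $v'=V_{-4}$ this gives $\alpha(V_{-5})=0$, which contradicts $d=-5$.
\end{proof}

\section{Realization of the five classes}\label{exist}

\subsection{Scalar equations from curves}
Let $(h,\Sigma,\infty)$ be as in Theorem \ref{th2}. For $h=6$, let $C$ be the quotient of $\Sigma$ by an involution fixing $\infty$. Choose a local parameter $\zeta$ at $\infty$, odd if $h=6$. The elements of $L$ with entries in $\mathcal O(\Sigma\setminus\infty)$ form a lattice $\fL_0$. Its index $d$ is $3$, $0$ or $-3$ for $h=2$, and $3$ or $-2$ for $h=6$.

Let $\mathcal M$ be the space of lattices that are $\mathcal O(C\setminus\infty)$-modules and are \'etale locally isomorphic to $\fL_0$. These are the adjoint bundles of torsors under the corresponding group scheme on $C$, trivialized on the formal disc at $\infty$. We use the infinitesimal form of the uniformization theorem \cite{BZF,He}: near each point, $\mathcal M$ is the projective limit of the complex manifolds $\mathcal M/\exp L_{>N}$, the algebra $L$ acts on it by holomorphic vector fields, and the tangent space at $\fL$ is $L/\fL$.

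Put $H_j=\fa_{\ge-1}\oplus\fm_{>j}$. Then
\begin{equation}\label{Hj}
\dim L/(\fL+H_j)-\dim(\fL\cap H_j)=j+1-d .
\end{equation}
The \emph{big cell} is the open subset of $\mathcal M$ where $L=\fL\oplus H_{d-1}$.

\begin{Prop}\label{model}
The big cell is not empty. Near each of its points, $\mathcal M/\exp\fa_{>0}$ is the jet space of one function $u(x)$, and $\Lambda$ is a multiple of $D$. The flows of $\fa_{<-1}$ are commuting S-integrable equations with the invariants $(h,\Sigma,\infty)$.
\end{Prop}

\begin{proof}
Work first at the generic point, and let $\Omega_j$ be the annihilator of $\fL+H_j$. By Lemma \ref{generic}, applied to $\fL^\perp$ and to $\fL$, we have $\Omega_j=0$ for $j\ll0$ and $\fL\cap H_j=0$ for $j\gg0$. The quotients $\Omega_j/\Omega_{j-1}$ have dimension $\le1$, and the Lie derivative along $\Lambda$ maps each of them injectively to the next. By \eqref{Hj}, they are nonzero exactly for $j\ge d$. So the generic point lies in the big cell.

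On the big cell, the tangent space of $\mathcal M/\exp\fa_{>0}$ has the topological basis $\Lambda$, $V_j$ ($j\ge d$). Let $\alpha$ be a generator of the line $\Omega_d$, and let $\alpha^{(i)}$ be its $i$-th Lie derivative along $\Lambda$. The common kernel of $\alpha$ and $\alpha^{(1)}$ is spanned by $\Lambda$ and the $V_j$ with $j\ge d+2$. For two different such $V_i,V_j$ we have
\[
d\alpha(V_i,V_j)=-\alpha([V_i,V_j])=0,
\]
because $d\ge-3$ implies $L_{\ge2d+5}\subset H_d$. Also $d\alpha(\Lambda,\cdot)=\alpha^{(1)}$. Hence $d\alpha$ has rank two on $\ker\alpha$.

By the Darboux theorem we may take $\alpha=du-u_1dx$. After a Legendre transformation if necessary, $\Lambda x\ne0$. Put $D=(\Lambda x)^{-1}\Lambda$. The functions $x$ and $D^iu$ are coordinates, since $dx$ and the $\alpha^{(i)}$ form a coframe. The fields $X_{-m}$ commute with $\Lambda$ and with each other, so the functions $Q_m=\alpha(X_{-m})$ define commuting evolution equations.

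Adjoin a variable $\tilde x$ and put $\cD=\Lambda+\p/\p\tilde x$, with $k$ scaled so that $[\cD,V(k)]=-kV(k)$. The field $e^{k\tilde x}V(k)$ commutes with $\cD$, and it is an eigenvector of $\ad X_l$ with eigenvalue proportional to $k^{-l}$. Put $\Psi=e^{k\tilde x}\alpha(V(k))$. Then $\chi=D\log\Psi$ is invariant under $\fa_{>0}$, and $\p_{Q_m}\log\Psi-Q_{m*}[\chi]$ is a nonzero constant multiple of $k^m$. So $Q_m$ has order $m$ for $m\ge2$, and $\chi$ is its wave series up to a scaling of $k$.

The coefficients of $\log\Psi$ provide $\tilde x$ and coordinates along the orbits of $\fa_{>0}$. If $\cD f=0$, then $(\cD+k)V(k)f=0$, so $f$ is killed by $L$ and is constant. Therefore $\mathcal M\times\C$ is the space of potentials of Sect.\,\ref{loop}, with the same $V(k)$. Since $[X(k),V(p)]\ne0$, the equation is S-integrable by Lemma \ref{Sint}. Its isotropy lattice is the generic point of $\mathcal M$.
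\end{proof}

Theorem \ref{th2} now follows from \eqref{RR} and Propositions \ref{inv}, \ref{excl} and \ref{model}.

\subsection{The equation of a plane cubic}
We use the notation of \eqref{AB}. Let $M(\cdot)$ be a $3\times3$ matrix of linear forms whose determinant is a nonzero multiple of $F$. The choice of this determinantal representation is the spectral parameter. Put
\begin{gather*}
M=M(\gamma),\qquad P=M^{-1}M(\gamma'),\qquad Z=M^{-1}M(\gamma'')+2A,\\
W=\tfrac38[P,Z^2]+\tfrac3{32}P[P,Z]P+\bigl(\tfrac14\kappa+\tfrac38A\bigr)[P,Z].
\end{gather*}

\begin{Prop}\label{lax}
The connection $d+\frac12M^{-1}dM+W\,dt$ is flat on solutions of \eqref{new}.
\end{Prop}

\begin{proof}
Let $\nabla Y=Y'+\frac12[P,Y]$. The coefficient of $\gamma''$ in $\gamma_t$ is $\det(\gamma,\gamma',\gamma_t)=u_t/(F\rho)$. So flatness means that
\[
\nabla W=\frac{u_t}{4F\rho}\,[P,Z].
\]
Let $G$ be the value of the polarization of $F$ on $(\gamma,\gamma',\gamma'')$, so that $A'=B+2G$. We have $\det(a+bP+c(Z-2A))=F(a\gamma+b\gamma'+c\gamma'')$. Hence $P$ and $Z$ are traceless and $\tr PZ=-6G$. The Cayley--Hamilton theorem for $bP+cZ$ gives
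\[
P^3=B-3AP,\qquad [P,ZPZ]=-[P^2,Z^2]-6G[P,Z].
\]
Direct differentiation gives
\[
\nabla P=Z-2A-P^2,\qquad \nabla Z=(\kappa+2A)P-2G-\tfrac12(PZ+ZP).
\]
From these four identities we obtain
\begin{align*}
\nabla[P,Z]&=-\tfrac32[P^2,Z],\\
\nabla[P,Z^2]&=-\tfrac12[P^2,Z^2]+(\kappa+2A)[P^2,Z]+2G[P,Z],\\
\nabla(P[P,Z]P)&=2[P^2,Z^2]-2A[P^2,Z]+\bigl(6G+\tfrac52B\bigr)[P,Z].
\end{align*}
Thus $\nabla W=\frac14\bigl(\kappa'+\frac{33}8A'-\frac{27}{16}B\bigr)[P,Z]$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
We identify \eqref{new} with a flow of Proposition \ref{model}. Choose linear coordinates $\gamma_i$, $i\in\mathbb Z/3$, in which $F$ has Hesse form. Let $\mathcal E$ be the cubic, with origin $(0:1:-1)$. For $a\in\mathcal E$ consider the Moore matrix $M_a(\gamma)=(a_{i-j}\gamma_{i+j})$. It satisfies
\[
\det M_a=-a_0a_1a_2F,\qquad M_{-a}=M_a^T,\qquad M_{a+\tau}=g_{-\tau}^TM_a\,g_\tau\quad(\tau\in\mathcal E[3])
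\]
up to scalar factors, where $\tau\mapsto g_\tau$ is the irreducible projective representation of $\mathcal E[3]$.

Put $\Sigma=\mathcal E/\mathcal E[3]\cong\mathcal E$, and let $\infty$ be the image of the origin. Consider the traceless matrix functions on $\mathcal E$ that are regular outside $\mathcal E[3]$ and satisfy $Y(a+\tau)=g_\tau^{-1}Y(a)g_\tau$. Let $\fL_\gamma$ consist of those with
\[
Y(-a)^TM_a(\gamma)+M_a(\gamma)Y(a)=0 .
\]
The form $M_a(\gamma)$ is nondegenerate outside $\mathcal E[3]$, so $\fL_\gamma$ is locally isomorphic to $\fL_0$. For any vector field $\delta$ on the jet space, the derivation $\delta+\frac12\ad(M^{-1}\delta M)$ preserves $\fL_\gamma$. Moreover $W\in\fL_\gamma$.

At the origin, $M_a(\gamma)$ is the skew form $\pm\det(\tilde\gamma,\cdot,\cdot)$ with $\tilde\gamma=(\gamma_0,\gamma_2,\gamma_1)$, and $\det M_a$ has a simple zero. Use the frame $\tilde\gamma,\tilde\gamma',\tilde\gamma''$, and rescale $M_a$ and $\zeta$. The leading terms of $M(\gamma)$, $M(\gamma')$ and $M(\gamma'')$ are then
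\[
\zeta E_{11}+E_{23}-E_{32},\qquad E_{31}-E_{13},\qquad E_{12}-E_{21}.
\]
So the unitary algebra of $M(\gamma)$ over $\C((\zeta))$ is isomorphic to $L$ as a filtered algebra. Further, $P=-E_{21}-\zeta^{-1}E_{13}+\cdots$ and $Z=\zeta^{-1}E_{12}-E_{31}+\cdots$. Adding the derivatives of the frame, we find that $\nabla$ and $\delta+\frac12\ad(M^{-1}\delta M)$ have the connection matrices
\begin{equation}\label{lead}
\tfrac12E_{21}+E_{32}-\tfrac12\zeta^{-1}E_{13}+\cdots,\qquad
\tfrac12\det(\gamma,\gamma',\delta\gamma)\,(E_{31}+\zeta^{-1}E_{12})+\cdots,
\end{equation}
where the omitted terms have degree $\ge0$ and $\ge-1$ respectively.

The leading term of the first matrix is conjugate to a multiple of $\Lambda$. By the lemma of Drinfeld and Sokolov \cite{DS}, we can choose the filtered isomorphism with $L$, with coefficients in $\A$, so that this connection matrix lies in $\C^\times\Lambda+\fa_{>0}$. The image of $\fL_\gamma$ defines a map $\varphi$ from the jet space to $\mathcal M/\exp\fa_{>0}$, which takes $D$ to a multiple of $\Lambda$.

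Here $d=-2$ and $H_{d-1}=L_{\ge-2}$. A functional vanishing on $\fL_\gamma+L_{\ge-2}$ is the product of a holomorphic differential and a traceless equivariant matrix function without poles. It is zero by the irreducibility of $g_\tau$. By \eqref{Hj}, $\varphi$ takes values in the big cell.

The contact form of Proposition \ref{model} vanishes on $L_{\ge-1}$ and not on $L_{-2}$. By \eqref{lead} its pullback is a nonvanishing multiple of $\det(\gamma,\gamma',d\gamma)$, that is, of $du-u_1dx$. Hence $\varphi$ is a contact transformation.

Finally, by Proposition \ref{lax} the flow \eqref{new} lifts to a derivation $\p_t+\ad\xi$ that preserves $\fL_\gamma$ and commutes with $\rho\nabla$. In the Drinfeld--Sokolov gauge this forces $\xi\in\fa$, with constant coefficients in degrees $<-1$. So $\varphi$ takes \eqref{new} to a constant linear combination of the flows $Q_m$, and Proposition \ref{model} applies.
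\end{proof}

\section{Conclusion}\label{con}

We have determined all spectral curves of scalar S-integrable evolution equations. By Remark \ref{complete}, this classifies the underlying homogeneous spaces up to commensurability of the isotropy lattices. We have not listed the equations inside a class up to contact transformations. That problem amounts to finding the lattices allowed by Proposition \ref{index}, and the choices of local variables, for which the quotient is a jet space. We also do not claim that germs with the same invariants, taken at unrelated points, are equivalent. Equations whose canonical densities have bounded order were not considered.

The hierarchy of \eqref{new} raises questions close to those of \cite{LWZ1,LWZ2}. One would like to find its Hamiltonian structures explicitly, and to compute their variational cohomology in the absence of a dispersionless limit. We expect the analogues of the Virasoro symmetries to come from vector fields on the punctured disc at $\infty$, and hence to deform the cubic.

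\begin{thebibliography}{99}

\bibitem{BZF} {\sc Ben-Zvi, D., and Frenkel, E.} Spectral curves, opers and integrable systems. {\em Publ. Math. IH\'ES 94} (2001), 87--159.

\bibitem{BM} {\sc Bilge, A.~H., and Mizrahi, E.} On the classifications of scalar evolution equations with non-constant separant. arXiv:1605.01173.

\bibitem{BT} {\sc Bruhat, F., and Tits, J.} Groupes r\'eductifs sur un corps local I, II. {\em Publ. Math. IH\'ES 41} (1972) and {\em 60} (1984).

\bibitem{BR} {\sc Buryak, A., and Rossi, P.} Deformations of the Riemann hierarchy and the geometry of $\overline{\mathcal M}_{g,n}$. arXiv:2504.02079.

\bibitem{CPS} {\sc Carlet, G., Posthuma, H., and Shadrin, S.} Deformations of semisimple Poisson pencils of hydrodynamic type are unobstructed. {\em J. Differential Geom. 108} (2018), 63--89.

\bibitem{CLL} {\sc Chen, H.~H., Lee, Y.~C., and Liu, C.~S.} Integrability of nonlinear Hamiltonian systems by inverse scattering method. {\em Phys. Scripta 20} (1979), 490--492.

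\bibitem{DJKM} {\sc Date, E., Jimbo, M., Kashiwara, M., and Miwa, T.} Transformation groups for soliton equations. Euclidean Lie algebras and reduction of the KP hierarchy. {\em Publ. RIMS 18} (1982), 1077--1110.

\bibitem{DS} {\sc Drinfeld, V.~G., and Sokolov, V.~V.} Lie algebras and equations of Korteweg--de Vries type. {\em J. Soviet Math. 30} (1985), 1975--2036.

\bibitem{DLZ} {\sc Dubrovin, B., Liu, S.-Q., and Zhang, Y.} On Hamiltonian perturbations of hyperbolic systems of conservation laws I. {\em Comm. Pure Appl. Math. 59} (2006), 559--615.

\bibitem{DZ} {\sc Dubrovin, B., and Zhang, Y.} Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov--Witten invariants. arXiv:math/0108160.

\bibitem{Fa} {\sc Faltings, G.} Stable $G$-bundles and projective connections. {\em J. Algebraic Geom. 2} (1993), 507--568.

\bibitem{FF} {\sc Feigin, B., and Frenkel, E.} Kac--Moody groups and integrability of soliton equations. {\em Invent. Math. 120} (1995), 379--408.

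\bibitem{He} {\sc Heinloth, J.} Uniformization of $\mathcal G$-bundles. {\em Math. Ann. 347} (2010), 499--528.

\bibitem{HS} {\sc Hern\'andez Heredero, R., and Sokolov, V.} The symmetry approach to integrability: recent advances. arXiv:1904.01953.

\bibitem{HI} {\sc Hern\'andez Iglesias, F.} A proof of the Hodge universality conjecture at nonzero dispersion. arXiv:2609.11469.

\bibitem{Kac} {\sc Kac, V.~G.} {\em Infinite dimensional Lie algebras}, 3rd ed. Cambridge University Press, 1990.

\bibitem{KN} {\sc Krichever, I.~M., and Novikov, S.~P.} Holomorphic bundles over algebraic curves and nonlinear equations. {\em Russian Math. Surveys 35}, 6 (1980), 53--79.

\bibitem{La} {\sc Laumon, G.} Un analogue global du c\^one nilpotent. {\em Duke Math. J. 57} (1988), 647--671.

\bibitem{Le} {\sc Lech, C.} A note on recurring series. {\em Ark. Mat. 2} (1953), 417--421.

\bibitem{LWZ1} {\sc Liu, S.-Q., Wang, Z., and Zhang, Y.} Variational bihamiltonian cohomologies and integrable hierarchies I: foundations. arXiv:2106.13038.

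\bibitem{LWZ2} {\sc Liu, S.-Q., Wang, Z., and Zhang, Y.} Variational bihamiltonian cohomologies and integrable hierarchies II: Virasoro symmetries. arXiv:2109.01845.

\bibitem{MS} {\sc Meshkov, A.~G., and Sokolov, V.~V.} Integrable evolution equations with constant separant. arXiv:1302.6010.

\bibitem{MSS} {\sc Mikhailov, A.~V., Shabat, A.~B., and Sokolov, V.~V.} The symmetry approach to classification of integrable equations. In {\em What is integrability?} Springer, 1991, pp.~115--184.

\bibitem{Os} {\sc Ostapenko, V.} Endomorphisms of lattices of a Lie algebra over formal power series field. {\em C. R. Acad. Sci. Paris S\'er. I Math. 315} (1992), 669--673.

\bibitem{Ro} {\sc Rowen, L.~H.} {\em Polynomial identities in ring theory}. Academic Press, 1980.

\bibitem{SW} {\sc Sanders, J.~A., and Wang, J.~P.} On the integrability of homogeneous scalar evolution equations. {\em J. Differential Equations 147} (1998), 410--434.

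\end{thebibliography}
\end{document}
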